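\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[A power saving for indivisibility of class numbers]{A power saving for the indivisibility of class numbers of quadratic fields}
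\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell\ge5$ be prime. We prove that, for every sufficiently large $X$, at least $X^{\frac12+\frac1{44}-\epsilon}$ imaginary quadratic fields of discriminant greater than $-X$ have class number prime to $\ell$. This improves the bound $\sqrt X/\log X$ of Kohnen and Ono by a power of $X$. The estimate holds under any finite set of local conditions met by at least one such field, and in particular under the conditions of Wiles' theorem. It follows from a general theorem on the square classes that support a half-integral weight modular form modulo $\ell$. We obtain the same exponent for real quadratic fields and for twists of certain elliptic curves with trivial $\ell$-Selmer group.
\end{abstract}

\maketitle

\section{Introduction}

Let $h(D)$ be the class number of the quadratic field with fundamental discriminant $D$. Gauss' genus theory determines the parity of $h(D)$, but no comparable description is known for divisibility by an odd prime $\ell$. The \emph{Cohen--Lenstra heuristics} \cite{CL} predict that the proportion of $D<0$ with $\ell\nmid h(D)$ is $\prod_{n\ge1}(1-\ell^{-n})$. For $\ell=3$, Davenport and Heilbronn \cite{DH} proved that the lower density is at least $\frac12$.

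For general $\ell$, Hartung \cite{Ha} showed that there are infinitely many such $D$. In 1999, Kohnen and Ono \cite{KO} used modular forms of weight $\frac32$ to prove that, for $\ell\ge5$,
\begin{equation}\label{eq:KO}
\#\{-X<D<0:\ \ell\nmid h(D)\}\gg \frac{\sqrt X}{\log X}.
\end{equation}
Their method gives the same bound for real quadratic fields (Ono \cite{On1}, Byeon \cite{By}) and for twists of elliptic curves with trivial $\ell$-Selmer group (James and Ono \cite{JO}).

Applications usually call for fields with prescribed behavior at finitely many primes. Here the basic existence result is the following \cite{Wi}; see also \cite{BRR}.

\begin{theorem*}[Wiles]
Let $\ell\ge5$ be prime, and let $S_+,S_-,S_0$ be disjoint finite sets of odd primes. Suppose that no prime of $S_+$ is $-1 \bmod \ell$, no prime of $S_0$ is $1\bmod\ell$, and no prime of $S_-$ is both $1\bmod\ell$ and $-1\bmod 4$. Then some imaginary quadratic field with class number prime to $\ell$ is split at $S_+$, inert at $S_-$ and ramified at $S_0$.
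\end{theorem*}

Beckwith \cite{Be} quantified this theorem by extending \eqref{eq:KO} to fields satisfying such conditions. The recent results of Lecouturier and Maire \cite{LM} on ray class groups and of Ho\`ang \cite{Ho} on CM extensions also have the strength of \eqref{eq:KO}. To our knowledge, the exponent $\frac12$ has not been improved in the literature. Our main theorem improves it.

\begin{theorem}\label{thm:main}
Let $\ell\ge5$ be prime, let $S$ be a finite set of primes, and let $D_0<0$ be a fundamental discriminant with $\ell\nmid h(D_0)$. If $\epsilon>0$, then for every sufficiently large $X$ we have
\[
\#\{-X<D<0:\ \ell\nmid h(D),\ D/D_0\in(\Q_r^\times)^2\text{ for all }r\in S\}\ge X^{\frac12+\frac1{44}-\epsilon}.
\]
\end{theorem}

Taking $D_0=-3$ and $S=\emptyset$ improves \eqref{eq:KO}. Taking $D_0$ from Wiles' theorem improves the count in \cite{Be}. The set $S$ may contain $2$ and $\ell$.

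Theorem \ref{thm:main} comes from a general result. Let $\ell$ be an odd prime and $\lambda$ a place of $\overline\Q$ above it. Let $k\ge1$, and let $f=\sum a(n)q^n\in M_{k+\frac12}(\Gamma_0(N),\psi)$ have $\lambda$-integral coefficients in a number field. We define
\[
\D_f:=\{d\ge1\text{ square-free}:\ a(dv^2)\not\equiv0 \!\!\pmod\lambda\text{ for some }v\ge1\}.
\]

\begin{theorem}\label{thm:general}
Suppose that $f$ is a cusp form, or that $f|T(p^2)=(1+p^{2k-1})f$ for all primes $p\nmid N$. If $\D_f$ is infinite and $\epsilon>0$, then for every sufficiently large $X$ we have
\[
\#\{d\in\D_f:\ d\le X\}\ge X^{\frac12+\frac1{44}-\epsilon}.
\]
\end{theorem}

Criteria for $\D_f$ to be infinite were given by Bruinier \cite{Br} and by Ono and Skinner \cite{OS}. We record two more applications.

\begin{corollary}\label{cor:real}
If $\ell\ge5$ is prime and $\epsilon>0$, then for every sufficiently large $X$ we have
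\[
\#\{0<D<X:\ \ell\nmid h(D)\}\ge X^{\frac12+\frac1{44}-\epsilon}.
\]
\end{corollary}

Let $E/\Q$ be an elliptic curve with conductor $N_E$, minimal discriminant $\Delta_E$ and quadratic twists $E_D$. Let $T_+$ be the set of primes $r$ such that $\ord_r(j_E)<0$ and $E/\Q_r$ is not a Tate curve, and let $T_-$ be the set of the other primes dividing $N_E$.

\begin{corollary}\label{cor:selmer}
Suppose that $E$ has a rational point of prime order $\ell\ge5$, that $\gcd(N_E,2\ell)=1$, and that $\ell\mid\ord_r(\Delta_E)$ for every prime $r\equiv-1\pmod\ell$. Suppose that some imaginary quadratic field with class number prime to $\ell$ is split at $T_+$, inert at $T_-$ and unramified at $\ell$. If $\epsilon>0$, then for every sufficiently large $X$ we have
\[
\#\{-X<D<0:\ \operatorname{rk}E_D(\Q)=0,\ \Sel_\ell(E_D)=0\}\ge X^{\frac12+\frac1{44}-\epsilon}.
\]
\end{corollary}

\begin{remark}
These bounds remain far from the positive proportion predicted by Cohen and Lenstra, and we have not optimized the constant $\frac1{44}$. They should be distinguished from bounds for the number of \emph{all} $n\le X$ with $a(n)\not\equiv0$, such as those of Bella\"iche, Green and Soundararajan \cite{BGS} and, for the parity of the partition function, of Wang \cite{Wan}. The square classes $d\le\sqrt X$ alone contain about $X^{3/4}$ integers $n\le X$. So even a lower bound $X^{3/4-\epsilon}$ for all coefficients would allow $\D_f$ to miss intervals $[Y,Y^{2}]$, and would not give a power saving for square classes at every $X$. Theorem \ref{thm:general} shows that $\D_f$ meets $[Y,Y^{1.92}]$ for every large $Y$.
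\end{remark}

Like Kohnen and Ono, we start from the operators $U(m)$ and Sturm's theorem. Their method attaches to each of many $m$ one discriminant of size $O(m^2)$ divisible by $m$. We attach about $Q$ such discriminants of size $O(m^2Q)$, which gains a factor $\sqrt Q$. The key point is that, for a positive proportion of primes $p$, multiplying $a(dv^2)$ by $\leg dp$ raises the level of $f$ modulo $\lambda$ only by $p$, instead of $p^2$. If few square classes occurred, then these twists would satisfy many linear relations to high order, and a determinant formed from them would vanish more than Sturm's theorem allows. To find a large nonzero determinant we need unusually small elements of $\D_f$, and a second determinant argument supplies them.

Section 2 collects what we need about modular forms modulo $\lambda$. Section 3 contains the two determinant arguments and the proofs of the results above, and Section 4 gives examples.

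\section{Half-integral weight forms modulo $\ell$}

\subsection{Sturm's Theorem for Determinants}
Let $\cO\subset\overline\Q\subset\mathbb C$ be the valuation ring of $\lambda$, and let $\F$ be its residue field. Congruences between coefficients or $q$-series are modulo $\lambda$. We write $e(x):=e^{2\pi ix}$ and $q^\xi:=e(\xi z)$. Enlarging $N$, we assume that $4\ell\mid N$, and we put
\[
\Gamma:=\Gamma_1(N),\qquad C:=\tfrac1{12}\left(k+\tfrac12\right)[\SL_2(\Z):\Gamma]\ge1 .
\]
In weight $w\in\frac12\Z$ the group $\Gamma$ acts by $(F|\gamma)(z):=(\Theta(\gamma z)/\Theta(z))^{-2w}F(\gamma z)$, where $\Theta=\sum_{n\in\Z}q^{n^2}$.

We call $F$ \emph{admissible} if it is a holomorphic modular form on $\Gamma\cap\Gamma(M)$ for some $M$ prime to $N$, and every $F|\gamma$ with $\gamma\in\Gamma$ has coefficients in $\cO$. We write $\overline F\in\F[[q^{1/M}]]$ for its reduction and $\ord F$ for the least exponent occurring in $\overline F$. Ranks of matrices of such series are taken over the fraction field. To \emph{truncate at $t$} is to delete all terms $q^\xi$ with $\xi>t$. The symbol $\mathbb E$ denotes the average over $\gamma\in\Gamma/(\Gamma\cap\Gamma(M))$.

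We use two standard facts about forms of integer weight $w$. Sturm's theorem \cite{St} says that a form on $\Gamma$ with coefficients in $\cO$ and nonzero reduction has order at most $\frac w{12}[\SL_2(\Z):\Gamma]$. The $q$-expansion principle \cite[VII, 3.12]{DR} says that if a form on $\Gamma(L)$ is $0$ modulo $\lambda$ and $\ell^j\,\|\,L$, then so are its translates by $\Gamma_0(\ell^j)$. Applying the latter to $F^4$, we find for admissible $F$ that
\begin{equation}\label{eq:qexp}
\overline F\ne0\quad\Longrightarrow\quad\overline{F|\gamma}\ne0\ \text{ for all }\gamma\in\Gamma .
\end{equation}

\begin{lemma}\label{lem:sturm}
Let $\mathbf F$ be a $\rho\times\rho$ matrix of admissible forms of weight $k+\frac12$ with $\det\overline{\mathbf F}\ne0$. Then $\mathbb E\,\ord\det(\mathbf F|\gamma)\le C\rho$. If $t>0$ and $s(\gamma)$ is the corank of $\overline{\mathbf F|\gamma}$ truncated at $t$, then
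\[
\mathbb E\,s(\gamma)\le C\rho/t .
\]
\end{lemma}

\begin{proof}
The product of the forms $\det(\mathbf F|\gamma)^4$ over $\Gamma/(\Gamma\cap\Gamma(M))$ is a form of integer weight on $\Gamma$. Its reduction is nonzero by \eqref{eq:qexp}, so Sturm's theorem gives the first claim. Now write each row of $\overline{\mathbf F|\gamma}$ as its truncation plus a tail, and expand the determinant. Every nonzero term contains at least $s(\gamma)$ tails. Hence $\ord\det(\mathbf F|\gamma)\ge ts(\gamma)$.
\end{proof}

\subsection{The Conjugates of $f|U(m)$}
The operator $U(m)$ replaces $a(n)$ by $a(mn)$. For a prime $p\nmid N$, Shimura's formula \cite[Theorem 1.7]{Sh} reads $T(p^2)=U(p^2)+p^{-1}R(p)$, where $R(p)$ replaces $a(n)$ by
\[
\psi(p)\leg{(-1)^kn}{p}p^ka(n)+\psi(p)^2p^{2k}a(n/p^2).
\]
We put $W(p):=R(p)-U(p^2)$. On $q$-series, the operators $U(p^2)$ and $R(p)$ commute with those belonging to other primes. We extend $R$ and $W$ multiplicatively to square-free integers.

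Let $m$ be square-free and prime to $N$. For a $q$-series $g$ put $g_m(z):=(g|U(m))(z/m)$. The group $\Gamma$ surjects onto $\SL_2(\Z/m\Z)$, so it acts transitively on the right on $\PP(m):=\prod_{p\mid m}\PP(\F_p)$. We write $x$ for the point $(1:x)$ and $\infty$ for $(0:1)$.

\begin{lemma}\label{lem:conj}
There are admissible forms $F_x$ of weight $k+\frac12$, indexed by $x\in\PP(m)$, such that $F_x|\gamma=F_{x\gamma}$ and
\begin{equation}\label{eq:conj}
F_x(z)=(f|R(m_\infty))_{m/m_\infty}(z+b).
\end{equation}
Here $m_\infty$ is the product of the primes with $x_p=\infty$, and $b\equiv x_p\pmod p$ for the other primes dividing $m$.
\end{lemma}

\begin{proof}
The form $f|U(m)$ has level $Nm$ and character $\psi\cdot\leg{4m}{\cdot}$ \cite[\S1]{Sh}. The substitution $z\mapsto z/m$ changes the theta multiplier by the same character $\leg{4m}{\cdot}$. Hence $f_m$ is invariant under $\Gamma\cap\Gamma^0(m)$, the stabilizer of $0\in\PP(m)$, and we may define $F_{0\gamma}:=f_m|\gamma$. Taking $\gamma$ to be a translation gives \eqref{eq:conj} when $m_\infty=1$.

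Now write $m=m'p$, and let $F'_{x'}$ be the forms attached in the same way to $f|T(p^2)$ and $m'$. We claim that
\begin{equation}\label{eq:trace}
\sum_{y\in\PP(\F_p)}F_{(x',y)}=pF'_{x'} .
\end{equation}
By the definition of the Hecke operator, $p^2f|T(p^2)$ is the trace of $f(z/p^2)$ from $\Gamma\cap\Gamma^0(p^2)$ to $\Gamma$. The intermediate trace to $\Gamma\cap\Gamma^0(p)$ is $\sum_{j\bmod p}f((z+pj)/p^2)=pf_p$. This proves \eqref{eq:trace} for $m'=1$. In general, apply this case to $f|U(m')$ on $\Gamma_1(Nm')$, substitute $z/m'$ for $z$, and use that $U(m')$ commutes with $T(p^2)$. This gives \eqref{eq:trace} for $x'=0$, and the action of $\Gamma$ gives it for all $x'$.

We prove \eqref{eq:conj} for all $f$ by induction on the number of infinite coordinates. Let $g:=f|R(m'_\infty)$, where $m'_\infty$ and $b$ belong to $x'$. By induction, the terms of \eqref{eq:trace} with $y\ne\infty$ sum to $p\,(g|U(p^2))_{m'/m'_\infty}(z+b)$, and the right side is $p\,(g|T(p^2))_{m'/m'_\infty}(z+b)$. Subtracting gives \eqref{eq:conj} for $(x',\infty)$. Admissibility follows from \eqref{eq:conj}.
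\end{proof}

We extend $[x]\mapsto F_x$ to a linear map $\sigma\mapsto F(\sigma)$ on $\cO[\PP(m)]=\bigotimes_{p\mid m}\cO[\PP(\F_p)]$. A \emph{difference of level $m$} is a tensor $\delta=\bigotimes_{p\mid m}([x_p]-[y_p])$. We call it \emph{finite} if none of the points $x_p,y_p$ is $\infty$. For any difference $\delta$,
\begin{equation}\label{eq:prob}
\text{the proportion of $\gamma$ with $\delta\gamma$ not finite is at most }\sum_{p\mid m}\frac2{p+1}.
\end{equation}

Let $A_m$ be the set of elements of exact order $m$ in $\Q/\Z$. For $\alpha\in A_m$ and $g=\sum c(n)q^n$ we set
\[
\sigma_\alpha:=\frac1m\sum_{b\bmod m}e(-b\alpha)[b],\qquad g[\alpha]:=\sum_{\xi\equiv\alpha\ (\mathrm{mod}\ 1)}c(m^2\xi)q^\xi .
\]
If $\alpha$ and $\beta$ have coprime orders, then $\sigma_{\alpha+\beta}=\sigma_\alpha\otimes\sigma_\beta$. By Fourier inversion at each prime, the $\sigma_\alpha$ with $\alpha\in A_m$ span the same $\cO$-module as the finite differences of level $m$. Finally, put
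\[
\omega_m:=\bigotimes_{p\mid m}\frac1p\sum_{x\in\F_p}([\infty]-[x]).
\]
If $\alpha\in A_m$ and $m'$ is square-free and prime to $mN$, then \eqref{eq:conj} gives
\begin{equation}\label{eq:three}
\begin{gathered}
F(\sigma_\alpha)=f[\alpha],\qquad F(\sigma_\alpha\otimes\omega_{m'})=(f|W(m'))[\alpha],\\
F(\sigma_\alpha\otimes[\infty])=(f|R(p))[\alpha]\quad\text{for }\infty\in\PP(\F_p),\ p\nmid mN .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:nonzero}
If $F(\sigma)\not\equiv0$ for some $\cO$-linear combination $\sigma$ of differences of level $m$, then $m$ divides an element of $\D_f$, provided $m>1$.
\end{lemma}

\begin{proof}
We have $F(\delta)\not\equiv0$ for some difference $\delta$. Choose $\gamma$ so that $\delta\gamma$ is finite. By \eqref{eq:qexp} we have $F(\delta\gamma)\not\equiv0$, so $f[\alpha]\not\equiv0$ for some $\alpha\in A_m$. Thus $a(mn)\not\equiv0$ for some $n$ prime to $m$.
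\end{proof}

\subsection{Two Sets of Primes}
From here through Section 3.3, $f$ satisfies the hypotheses of Theorem \ref{thm:general}, and $\D:=\D_f$. We choose primes by an argument of Serre, as used in half-integral weight by Ono \cite{On2}.

The form $f$ is a finite sum of eigenforms for the $T(p^2)$, $p\nmid N$, with algebraic coefficients and bounded denominators \cite{SS}. By the Shimura correspondence \cite{Sh}, each system of eigenvalues either belongs to a cusp form of weight $2k$ or has the shape $\chi(p)(1+p^{2k-1})$ for a Dirichlet character $\chi$. In both cases, by Deligne's theorem in the first, the eigenvalues are traces of Frobenius in a continuous two-dimensional $\lambda$-adic Galois representation in which complex conjugation has trace $0$. Reducing modulo a high power of $\ell$, we obtain a finite Galois extension $\Omega/\Q$ with the following property. Among the primes $p\nmid N$ unramified in $\Omega$, let $\cP_+$ consist of those with trivial Frobenius, and let $\cP_-$ consist of those whose Frobenius is the class of complex conjugation. Then
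\begin{equation}\label{eq:hecke}
f|T(p^2)\equiv2f\quad(p\in\cP_+),\qquad f|T(p^2)\equiv0\quad(p\in\cP_-).
\end{equation}
We enlarge $\Omega$ so that it contains $e(1/N)$ and $\sqrt n$ for $1\le n\le C$. Both sets of primes have positive density by Chebotarev's theorem.

\begin{lemma}\label{lem:normal}
In proving Theorem \ref{thm:general} from \eqref{eq:hecke}, we may assume that $a(d)\not\equiv0$ for every $d\in\D$.
\end{lemma}

\begin{proof}
Let $\F_0\subset\F$ be a finite field containing the reductions of the $a(n)$ and of the values of $\psi$. Consider the images of $f$ under all products of operators $T(p^2)$, where $T(p^2)=U(p^2)$ for $p\mid N$. Each image $g$ satisfies \eqref{eq:hecke} and $\D_g\subset\D$. By Lemma \ref{lem:sturm}, their reductions span a finite-dimensional $\F_0$-space. Choose images $g_1,\dots,g_s$ whose reductions form a basis.

Let $d\in\D$, and let $v$ be minimal with $a(dv^2)\not\equiv0$. If $p\mid v$, then the coefficient of $f|T(p^2)$ at $d(v/p)^2$ is congruent to $a(dv^2)$. Repeating this, we find an image whose $d$th coefficient is a unit, so the same holds for some $g_i$. Now replace $f$ by $\sum c_ig_i$, where the $c_i\in\cO$ have reductions that are linearly independent over $\F_0$.
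\end{proof}

We make this assumption from now on. If $p\in\cP_\pm$, then $p\equiv\pm1\pmod N$. Since $\psi$ is even and $4\ell\mid N$, we get in both cases
\begin{equation}\label{eq:R}
f|R(p)\equiv\sum_{n\ge0}\left(\leg np a(n)+a(n/p^2)\right)q^n .
\end{equation}
For $r\in\cP_+$, \eqref{eq:hecke} gives $f|W(r)\equiv2(f|R(r)-f)$. So if $r_1,\dots,r_j\in\cP_+$ are distinct and $\leg n{r_i}=-1$ for all $i$, then
\begin{equation}\label{eq:W}
\text{the $n$th coefficient of $f|W(r_1\cdots r_j)$ is congruent to }(-4)^ja(n).
\end{equation}
For $p\in\cP_-$, \eqref{eq:hecke} gives $f|R(p)\equiv f|U(p^2)$. By \eqref{eq:R} and induction on the power of $p$ in $v$, it follows that
\begin{equation}\label{eq:twist}
a(dv^2p^2)\equiv\leg dp a(dv^2)\qquad(p\in\cP_-,\ p\nmid d,\ v\ge1).
\end{equation}
Thus $R(p)$ multiplies the whole square class of $d$ by $\leg dp$, including the indices divisible by $p$.

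\begin{lemma}\label{lem:P0}
There is a subset $\cP_0\subset\cP_-$ of positive density such that every $p\in\cP_0$ divides some $d\in\D$ with $d\le Cp^2$.
\end{lemma}

\begin{proof}
Since $\D$ is infinite, there is $d_0\in\D$ with $\sqrt{d_0}\notin\Omega$. The set $\cP_0$ of $p\in\cP_-$ with $\leg{d_0}p=-1$ has positive density. For $p\in\cP_0$, take $m=p$ in Lemma \ref{lem:conj} and put $G:=F_\infty-f$. By \eqref{eq:R}, the $d_0$th coefficient of $G$ is a unit. Also $\ord G>C$, because $\leg np=1$ for $1\le n\le C$. The other conjugates of $G$ are
\[
F_b-f\equiv G+\sum_{\alpha\in A_p}e(b\alpha)f[\alpha]\qquad(b\in\F_p).
\]
By Lemma \ref{lem:sturm}, one of them has order at most $C$. Hence $a(pn)\not\equiv0$ for some $n\le Cp$ prime to $p$.
\end{proof}

\section{Proofs of the Theorems and Corollaries}

Fix $0<\epsilon<1$ and let $Z$ be large. Implied constants may depend on $f$, $\lambda$ and $\epsilon$. We write $n\sim y$ for $y<n\le2y$, and $A\lesssim B$ for $A\ll B(\log Z)^{O(1)}$. For square-free $m>1$ prime to $N$, put
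\[
\D(m,t):=\{d\in\D:\ m\mid d,\ d\le m^2t\}.
\]
An \emph{exponent of level $m$} is a number $\xi$ such that $q^\xi$ occurs in $\overline{f[\alpha]}$ for some $\alpha\in A_m$. Every such exponent has the form $\xi_dv^2$, where $d\in\D$, $m\mid d$, $\xi_d:=d/m^2$, and $v$ is prime to $m$. Conversely, for such $d$ the number $\xi_d$ is an exponent by Lemma \ref{lem:normal}. By \eqref{eq:twist}, so is $\xi_du^2$ for every $u\in\cP_-$ not dividing $d$.

We will use Tur\'an's theorem that a graph with $\nu$ vertices and at most $I$ edges has an independent set of size at least $\nu^2/(\nu+2I)$.

\subsection{Finding Small Square Classes}
Our first lemma says that if few elements of $\D$ are divisible by $m$, then one of them is much smaller than $m^2$.

\begin{lemma}\label{lem:small}
Let $r_1\sim Z^{15}$, $r_2\sim Z^{19}$ and $p\sim Z^4$ be primes, and put $m=r_1r_2p$. Suppose that $m$ divides an element of $\D$ and that $\#\D(m,Z^{12})\le Z^{8-\epsilon}$. If $Z$ is large enough, then $\D(m,Z^{-16})$ is nonempty.
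\end{lemma}

\begin{proof}
Put $K:=Z^{8-\epsilon}$, $Y:=Z^6$ and $B:=Z^{19}$. The integers $m_1:=r_1p$ and $m_2:=r_2$ both exceed $B$. Let $\rho\ge1$ be the rank of
\[
\mathbf M:=\bigl(\,\overline{f[\alpha+\beta]}\,\bigr)_{\alpha\in A_{m_1},\ \beta\in A_{m_2}} .
\]
Each exponent of level $m$ occurs in exactly one entry of $\mathbf M$. Two reduced fractions $n/m$ and $n'/m$ belong to the same row when $n\equiv n'\pmod{m_1}$, and to the same column when $n\equiv n'\pmod{m_2}$. We begin with three observations.

\smallskip
(a) \emph{If a set of $\nu$ rows and columns contains all exponents $\xi\le4C$, then $\rho\le2\nu$.}

The $\sigma_\alpha$ are combinations of differences. So there are differences $\delta_i$ of level $m_1$ and $\delta'_j$ of level $m_2$ such that the $\rho\times\rho$ matrix $\mathbf F=(F(\delta_i\otimes\delta_j'))$ has $\det\overline{\mathbf F}\neq0$. In $\overline{\mathbf F|\gamma}$, the block where $\delta_i\gamma$ and $\delta_j'\gamma$ are finite is obtained from $\mathbf M$ by multiplying on both sides by matrices over $\F$. Its truncation at $4C$ therefore has rank at most $\nu$. By \eqref{eq:prob}, the average number of rows and columns outside this block is at most $6\rho/Z^4\le\rho/4$. Lemma \ref{lem:sturm} gives $\rho-\nu-\rho/4\le\rho/4$.

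\smallskip
(b) \emph{Let $\eta_1,\dots,\eta_\nu$ be exponents lying in distinct rows and distinct columns. Let $I$ be the number of exponents that lie in the column of some $\eta_j$ and are smaller than $\eta_j$. Then $\rho\ge\nu^2/(\nu+2I)$.}

Join $i\neq j$ by an edge if one of these $I$ exponents lies in the row of $\eta_i$ and the column of $\eta_j$. An independent set determines a square submatrix in which each diagonal entry has strictly smaller order than the other entries of its column. This submatrix is nonsingular, so Tur\'an's theorem gives the claim.

\smallskip
(c) \emph{Let $i\in\{1,2\}$ and let $n,n'$ be prime to $m$. The number of coprime pairs $1\le u,v\le y$ with $nu^2\equiv n'v^2\pmod{m_i}$ is $O(1+y^2/B)$.}

Both $u$ and $v$ are units modulo $m_i$, and $u/v$ takes at most four values modulo $m_i$. Two distinct pairs giving the same value satisfy $|uv'-u'v|\ge m_i$. The angle between them is therefore at least $B/(2y^2)$, which proves (c).

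\smallskip
Let $\xi_*$ be the least exponent. It has the form $\xi_{d_*}$, and $\xi_*\le4C$ by (a). Put $V:=\xi_*^{-1/2}$, and suppose that the lemma fails. Then
\[
1\ll V<Z^8 .
\]

First apply (b) to the exponents $\xi_*u^2$, where $u\in\cP_-$, $u\le YV$ and $u\nmid d_*$. There are $\gtrsim YV$ of them, and they are at most $Y^2$. They lie in distinct rows and columns, because $u<Z^{14}$ is less than $r_1/2$ and $r_2/2$. If $\xi_dv^2<\xi_*u^2$ is an exponent, then $d\in\D(m,Y^2)$ and $v<u$. As $u$ is prime, $u$ and $v$ are coprime. So (c) gives $I\ll K(1+Y^2V^2/B)$, and hence
\begin{equation}\label{eq:first}
\rho\gtrsim\min\left(YV,\frac{Y^2V^2}K,\frac BK\right)\ge\min(Z^6V,\ Z^4V^2,\ Z^{11}).
\end{equation}

Next, run through $d\in\D(m,4C)$ in increasing order, and select $d$ if $\xi_d$ shares neither its row nor its column with $\xi_{d'}$ for a previously selected $d'$. Every exponent $\xi_dv^2\le4C$ then shares a row or a column with a fraction $\xi_{d'}v^2\le4C$, where $d'$ is selected. By (a),
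\[
\rho\le4\sum_{d\text{ selected}}(4C/\xi_d)^{1/2}.
\]
Splitting this sum dyadically, we find $V_1$ with $1\ll V_1\le V$ and a set $\mathcal J$ of $J\le K$ selected elements, each with $\xi_d^{-1/2}\sim V_1$, such that
\begin{equation}\label{eq:dyadic}
\rho\lesssim JV_1 .
\end{equation}

Consider the exponents $\xi_du^2$ with $d\in\mathcal J$, $u\in\cP_-$, $u\le YV_1$ and $u\nmid d$. There are $\gtrsim JYV_1$ of them, and they are at most $Y^2$. If two of them share a row or a column, then their primes $u$ differ, by the selection rule. By (c), there are $O(J^2(1+Y^2V_1^2/B))$ such pairs. Tur\'an's theorem yields
\[
\nu\gtrsim\min(JYV_1,\ Y^2V_1^2,\ B)
\]
of these exponents in distinct rows and columns. In all there are at most $KYV$ exponents $\xi\le Y^2$, so both $\nu$ and the number $I$ in (b) are at most $KYV$. Thus $\nu^2\le3KYV\rho$. Using \eqref{eq:dyadic} in the first case, we see that one of the following holds:
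\[
\text{(i)}\ \ Y\rho\lesssim KV,\qquad
\text{(ii)}\ \ Y^3V_1^4\lesssim KV\rho,\qquad
\text{(iii)}\ \ B^2\lesssim KYV\rho .
\]

Case (i) gives $\rho\lesssim Z^2V$, whereas \eqref{eq:first} gives $\rho\gtrsim Z^3V$. In case (iii), the bound $\rho\lesssim KV$ from \eqref{eq:dyadic} gives $Z^{38}\lesssim K^2V^2Y\le Z^{38-2\epsilon}$. Both are impossible.

Case (ii) says that $Z^{10+\epsilon}V_1^4\lesssim V\rho$. By \eqref{eq:dyadic} we have $V_1\gtrsim\rho/Z^8$. Using first $V_1^4\gg V_1\gtrsim\rho/Z^8$ and then $V_1^4\gtrsim\rho^4/Z^{32}$, we obtain
\[
V\gtrsim Z^{2+\epsilon}\qquad\text{and}\qquad\rho^3\lesssim Z^{22-\epsilon}V .
\]
The first bound reduces \eqref{eq:first} to $\rho\gtrsim\min(Z^6V,Z^{11})$. The second then forces $V^2\lesssim Z^{4-\epsilon}$ or $V\gtrsim Z^{11}$. This contradicts $Z^{2+\epsilon}\lesssim V<Z^8$.
\end{proof}

\subsection{Independence of Quadratic Twists}
The second lemma uses small square classes to produce many large ones.

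\begin{lemma}\label{lem:many}
Let $r_1\sim Z^{15}$, $r_2\sim Z^{19}$ and $r_3\sim Z^8$ be primes in $\cP_+$. Let $\cQ$ be a set of primes $p\in\cP_-$ with $p\sim Z^4$. Suppose that for each $p\in\cQ$ there is $d_p\in\D(r_1r_2p,Z^{-16})$ with $\leg{d_p}{r_3}=-1$. If $Z$ is large enough, then
\[
\#\D(r_1r_2r_3,\,12CZ^4)\gg\frac{\#\cQ}{\log Z}.
\]
\end{lemma}

\begin{proof}
Put $Q:=Z^4$, $m:=r_1r_2r_3$, $t:=12CQ$ and $K:=\#\D(m,t)$. Consider the matrix with entries $F([x]\otimes\delta)$. Its rows are indexed by the pairs $(p,x)$ with $p\in\cQ$ and $x\in\PP(\F_p)$, and its columns by the differences $\delta$ of level $m$. Let $\rho$ be the rank of its reduction. It suffices to prove that
\begin{equation}\label{eq:rank}
\frac{Q\cdot\#\cQ}{\log Z}\ll\rho\ll QK .
\end{equation}

For the lower bound, take the combinations $\sigma_\alpha$ of rows, with $\alpha\in\bigcup_{p\in\cQ}A_p$, and the combinations $\sigma_\beta\otimes\omega_{r_3}$ of columns, with $\beta\in A_{r_1r_2}$. By \eqref{eq:three}, the matrix with entries $\overline{(f|W(r_3))[\alpha+\beta]}$ has rank at most $\rho$. Let $p\in\cQ$, and let $u\in\cP_-$ satisfy $u\le Q/2$ and $u\nmid d_p$. By \eqref{eq:W} and \eqref{eq:twist}, this matrix contains a nonzero term $q^\xi$ with
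\[
\xi=\frac{d_pu^2}{(r_1r_2p)^2}\le\frac1{4Q^2}.
\]
Distinct pairs $(p,u)$ give distinct rows, since $u<p/2$. So there are $\gg Q\cdot\#\cQ/\log Z$ rows whose least power of $q$ has exponent in $(0,1/(4Q^2)]$. In each such row, that power occurs in exactly one column. If two rows $\alpha\in A_p$ and $\alpha'\in A_{p'}$ used the same column, then their least exponents would differ by a nonzero multiple of $1/(pp')\ge1/(4Q^2)$, which is impossible. These rows are therefore linearly independent, and the lower bound follows.

For the upper bound, choose a $\rho\times\rho$ submatrix $\mathbf F$ of the original matrix with $\det\overline{\mathbf F}\ne0$. Given $\gamma\in\Gamma$, call a row $(p,x)$ of $\mathbf F$ \emph{special} if $x\gamma=\infty$, and call a column $\delta$ \emph{bad} if $\delta\gamma$ is not finite. Each $p$ gives at most one special row. On average there are at least $\rho/(3Q)$ special rows. By \eqref{eq:prob}, there are on average at most $6\rho/Z^8\le\rho/(12Q)$ bad columns.

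Consider the block of $\overline{\mathbf F|\gamma}$ formed by the special rows and the columns that are not bad, truncated at $t$. For such a column write $\delta\gamma=\sum_{\beta\in A_m}c_\beta\sigma_\beta$. By \eqref{eq:three}, its entry in the special row belonging to $p$ is the truncated reduction of
\[
\sum_{\beta\in A_m}c_\beta\,(f|R(p))[\beta].
\]
By \eqref{eq:R}, only the square classes $d\in\D(m,t)$ contribute. If $p$ divides none of them, then \eqref{eq:twist} shows that this row of the block equals
\[
\sum_{d\in\D(m,t)}\leg dp\mathbf w_d ,
\]
where the row vectors $\mathbf w_d$ do not depend on $p$. Each $d\in\D(m,t)$ is less than $Z^{89}$, so at most $22K$ primes of $\cQ$ divide one of them. The block therefore has rank at most $23K$.

It follows that the corank $s(\gamma)$ of $\overline{\mathbf F|\gamma}$ truncated at $t$ satisfies
\[
s(\gamma)\ge\#\{\text{special rows}\}-\#\{\text{bad columns}\}-23K .
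\]
Lemma \ref{lem:sturm} now gives $\frac\rho{3Q}-\frac\rho{12Q}-23K\le\frac\rho{12Q}$, which is the upper bound in \eqref{eq:rank}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}
Given a large $X$, define $Z$ by $X=768CZ^{88}$. Since $\frac{46}{88}=\frac12+\frac1{44}$, it suffices to derive a contradiction from
\begin{equation}\label{eq:contra}
\#\{d\in\D:\ d\le X\}\le Z^{46-2\epsilon}.
\end{equation}
Let $\cR_1,\cR_2,\cR_3$ be the sets of primes $r\in\cP_+$ with $r\sim Z^{15}$, $r\sim Z^{19}$ and $r\sim Z^8$, respectively.

Call a square-free integer $1<d\le X$ \emph{biased} if, for some $i$, fewer than a third of the $r\in\cR_i$ satisfy $\leg dr=-1$. In that case $\sum_{r\in\cR_i}\leg dr\ge\frac14\#\cR_i$. We count biased integers by a standard use of the large sieve inequality \cite[Theorem 7.13]{IK},
\[
\sum_{\substack{\chi\text{ primitive}\\ \text{conductor}\,\le\,4X}}\Bigl|\sum_{n\le H}c_n\chi(n)\Bigr|^2\le(H+16X^2)\sum_{n\le H}|c_n|^2 .
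\]
Apply it to $(\sum_{r\in\cR_i}\chi(r))^{25}$. If the primes of $\cR_i$ are $\sim y$, then $H=(2y)^{25}\ge16X^2$ and $\sum|c_n|^2\le25!\,(\#\cR_i)^{25}$. As $\#\cR_i\gg y/\log Z$, there are $O((\log Z)^{25})$ biased integers. Hence the set $\cQ_0$ of primes $p\in\cP_0$ with $p\sim Z^4$ that divide no biased integer has $\gg Z^4/\log Z$ elements.

Let $p\in\cQ_0$, and let $d\in\D$ be the multiple of $p$ given by Lemma \ref{lem:P0}. It is not biased, so $\leg d{r_1}=\leg d{r_2}=-1$ for at least a ninth of the pairs $(r_1,r_2)\in\cR_1\times\cR_2$. For these pairs, \eqref{eq:three} and \eqref{eq:W} give $F(\sigma_\alpha\otimes\omega_{r_1r_2})\not\equiv0$, where $\alpha=d/p^2\in A_p$. By Lemma \ref{lem:nonzero}, $r_1r_2p$ divides an element of $\D$.

The sets $\D(r_1r_2p,Z^{12})$ lie in $[1,X]$, and each $d\le X$ belongs to $O(1)$ of them. By \eqref{eq:contra}, only $O(Z^{38-\epsilon})$ of them have more than $Z^{8-\epsilon}$ elements, while $\cR_1\times\cR_2\times\cQ_0$ has $\gtrsim Z^{38}$ elements. So Lemma \ref{lem:small} applies to at least a tenth of the triples $(r_1,r_2,p)$. For each of these triples, choose $d\in\D(r_1r_2p,Z^{-16})$. This $d$ is not biased, so $\leg d{r_3}=-1$ for at least a third of the $r_3\in\cR_3$.

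We have found a suitable $d$ for at least $\frac1{30}$ of all quadruples $(r_1,r_2,r_3,p)$. Hence at least $\frac1{60}$ of the triples $(r_1,r_2,r_3)$ satisfy the hypotheses of Lemma \ref{lem:many} with a set $\cQ$ of size at least $\frac1{60}\#\cQ_0$. This gives $\gtrsim Z^{42}$ sets $\D(r_1r_2r_3,12CZ^4)$, each with $\gtrsim Z^4$ elements. They lie in $[1,X]$, and each $d\le X$ belongs to $O(1)$ of them. Therefore $\#\{d\in\D:d\le X\}\gtrsim Z^{46}$, contradicting \eqref{eq:contra}. \qed

\subsection{Proof of Theorem \ref{thm:main}}
We treat the imaginary and real cases together. Let $\chi_D$ be the quadratic character of discriminant $D$.

\begin{lemma}\label{lem:eis}
Let $\ell\ge5$ and $k\in\{1,\ell-1\}$. Let $D_0\ne1$ be a fundamental discriminant with $(-1)^kD_0>0$, and with $\ell\nmid D_0$ if $k>1$. Suppose that $L(1-k,\chi_{D_0})$ is an $\ell$-adic unit, and let $S$ be a finite set of primes. Then for every large $X$ there are at least $X^{\frac{23}{44}-\epsilon}$ fundamental discriminants $D$ with $0<(-1)^kD<X$ such that $L(1-k,\chi_D)$ is an $\ell$-adic unit and $D/D_0\in(\Q_r^\times)^2$ for all $r\in S$.
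\end{lemma}

\begin{proof}
If $(-1)^kn=Dv^2$ with $D$ a fundamental discriminant or $1$, put
\[
H(k,n):=L(1-k,\chi_D)\sum_{j\mid v}\mu(j)\chi_D(j)j^{k-1}\sigma_{2k-1}(v/j),
\]
where $\sigma_{2k-1}$ is the divisor sum. Put $H(k,0):=\zeta(1-2k)$, and $H(k,n):=0$ for all other $n$. For $k\ge2$, Cohen \cite{Co} proved that $\sum H(k,n)q^n\in M_{k+\frac12}(\Gamma_0(4))$. For $k=1$, Zagier \cite{Za} proved that this series is the holomorphic part of a harmonic Maass form of moderate growth on $\Gamma_0(4)$, whose nonholomorphic part is supported on the indices $-v^2$, $v\in\Z$.

Enlarge $S$ so that it contains $2$, $\ell$, and a prime inert in $\Q(\sqrt{D_0})$. Let $\mathcal A$ be the set of integers $n$ with $n/|D_0|\in(\Z_r^\times)^2$ for all $r\in S$, and put
\[
f:=\sum_{n\in\mathcal A,\ n>0}H(k,n)q^n .
\]
Let $n_0$ be the largest divisor of $|D_0|$ composed of primes of $S$. To restrict a Fourier expansion to $\mathcal A$, one applies $U(n_0)$, takes a linear combination of twists by real characters modulo $8\prod_{r\in S}r$, and substitutes $n_0z$ for $z$. When $k=1$, the inert prime ensures that $\mathcal A$ contains no integer $-v^2$. So, as in Beckwith's construction \cite[Section 2.2]{Be}, the nonholomorphic part disappears. In all cases $f\in M_{k+\frac12}(\Gamma_0(N))$ for some $N$ divisible by the primes of $S$.

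The coefficients of $f$ are $\ell$-integral. For $k=1$ this holds because $L(0,\chi_D)$ is $h(D)$ divided by $1$, $2$ or $3$. For $k=\ell-1$ it follows from \cite[Theorem 5.11, Corollary 5.13]{Was}, since each $D$ that occurs satisfies $D\ne1$ and $\ell\nmid D$. For $p\nmid N$ we have $n\in\mathcal A$ if and only if $p^2n\in\mathcal A$, so the formula for $H(k,n)$ gives $f|T(p^2)=(1+p^{2k-1})f$.

It remains to see that $\D_f$ is infinite. The primes with $\chi_{D_0}(p)=-1$ have density $\frac12$, and those with $p\equiv-1\pmod\ell$ have density at most $\frac14$. So infinitely many $p\nmid N$ satisfy the first condition and not the second. For these primes, the coefficient of $F(\omega_p)=f|W(p)$ at $|D_0|$ is
\[
-(1+p^k)(1+p^{k-1})\,L(1-k,\chi_{D_0}),
\]
which is a unit. By Lemma \ref{lem:nonzero}, each such $p$ divides an element of $\D_f$.

Theorem \ref{thm:general} therefore applies. For $d\in\D_f$, the discriminant $D$ of $\Q(\sqrt{(-1)^kd})$ satisfies $|D|\le4d$ and the local conditions. Moreover $L(1-k,\chi_D)$ is a unit, because an integer multiple of it is.
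\end{proof}

Theorem \ref{thm:main} is the case $k=1$ of Lemma \ref{lem:eis}. \qed

\subsection{Proof of Corollary \ref{cor:real}}
Let $D>1$ be prime to $\ell$, and let $\varepsilon_D$ be the fundamental unit of $\Q(\sqrt D)$. The Kummer congruences and the $\ell$-adic class number formula \cite[Theorem 5.11, Corollary 5.13, Theorem 5.24]{Was} give
\[
L(2-\ell,\chi_D)\equiv L_\ell(1,\chi_D)=\pm\frac{2(\ell-\chi_D(\ell))}{\sqrt D}\cdot h(D)\cdot\frac{\log_\ell\varepsilon_D}{\ell}\pmod\ell .
\]
The first factor is a unit, and the last is integral because $\ell$ is unramified. So $L(2-\ell,\chi_D)$ is a unit if and only if both $h(D)$ and $\ell^{-1}\log_\ell\varepsilon_D$ are.

Following Byeon \cite{By}, let $D_0$ be the discriminant of $\Q(\sqrt{\ell^2+4})$. The unit $\eta=(\ell+\sqrt{\ell^2+4})/2$ satisfies $\eta^2=1+\ell\eta$, so $\ell^{-1}\log_\ell\eta$ is a unit. As $\eta$ is a power of $\varepsilon_{D_0}$, the number $\ell^{-1}\log_\ell\varepsilon_{D_0}$ is a unit too. The bound $h(D)\le\sqrt D/2$ of Le \cite{Le} gives $h(D_0)<\ell$. Now apply Lemma \ref{lem:eis} with $k=\ell-1$ and $S=\{\ell\}$. \qed

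\subsection{Proof of Corollary \ref{cor:selmer}}
Since $E$ has good reduction at the odd prime $\ell$, its point of order $\ell$ is not in the kernel of reduction modulo $\ell$. Under our hypotheses, Frey's theorem \cite{Fr} (see also \cite[Section 3.3]{Be}) says the following. If $D<0$ is prime to $\ell$, and $\Q(\sqrt D)$ is split at $T_+$ and inert at $T_-$, then $\Sel_\ell(E_D)=0$ if and only if $\ell\nmid h(D)$. Apply Theorem \ref{thm:main} to the given field, with $S=T_+\cup T_-\cup\{\ell\}$. The resulting twists have trivial $\ell$-Selmer group, and hence rank $0$. \qed

\section{Examples}

\begin{example}
Let $\ell=5$ and $p=19$. For the Hurwitz class numbers $H(n)=H(1,n)$ we have
\[
H(3\cdot19^2)=\tfrac{19}3\equiv-H(3),\qquad H(4\cdot19^2)=\tfrac{21}2\equiv H(4)\pmod5 .
\]
As $\leg3{19}=-1$ and $\leg4{19}=1$, these are instances of the twisting relation \eqref{eq:twist}.
\end{example}

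\begin{example}
Let $\ell=5$, and ask for fields in which $2$ and $11$ are inert and $19$ splits. Each of these three conditions falls outside the hypotheses of Wiles' theorem. However, $\Q(\sqrt{-3})$ satisfies all of them and has class number $1$. By Theorem \ref{thm:main}, for every large $X$ at least $X^{0.522}$ such fields have $-X<D<0$ and $5\nmid h(D)$.
\end{example}

\begin{example}
The curve $E=X_0(11)$ has a rational point of order $5$ and split multiplicative reduction at $11$. Thus $T_+=\emptyset$ and $T_-=\{11\}$, and Corollary \ref{cor:selmer} applies with the field $\Q(\sqrt{-3})$. For every large $X$ we obtain
\[
\#\{-X<D<0:\ \operatorname{rk}E_D(\Q)=0,\ \Sel_5(E_D)=0\}\ge X^{0.522}.
\]
\end{example}

\end{document}
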